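\documentclass[english]{article}
\usepackage{amsmath,amssymb}
\usepackage{babel}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{Beyond Rankin's Bound in the Hales-Jewett Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hales-Jewett number $HJ(k,r)$ is the least $n$ such that every
$r$-colouring of $[k]^{n}$ has a monochromatic line. For fixed $k$,
the best lower bound has been $\exp(c(\log r)^{\lceil\log_{2}k\rceil})$,
which comes from Rankin's 1961 construction of sets without arithmetic
progressions. We raise the exponent from $\lceil\log_{2}k\rceil$ to $k-1$.
The same improvement holds for the density Hales-Jewett theorem and for
corners in higher dimensions. We also prove a bound that is uniform in $k$,
and show that the active set of a monochromatic line may need
$\exp(c(\log r)^{k-2})$ intervals.
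\end{abstract}

\section{Introduction}

We begin with the definitions. Write $[k]=\{1,\dots,k\}$, and regard
the elements of $[k]^{n}$ as words. To specify a \textit{combinatorial line},
choose a nonempty set $S\subset[n]$, the \textit{active set}, and fix the
letters outside $S$. The line consists of the $k$ words obtained by writing
one and the same letter in every position of $S$. All logarithms below
are to base 2.

\medskip
\textbf{Theorem (Hales-Jewett \cite{HJ}).} Given $k$ and $r$, if $n$ is
large enough then every $r$-colouring of $[k]^{n}$ contains a monochromatic
combinatorial line.
\medskip

Let $HJ(k,r)$ be the least such $n$. Shelah \cite{Sh} bounded it by about
$k$ iterations of the tower function. His proof also gives
$I(k,r)\leq HJ(k-1,r)$, where $I(k,r)$ is the least $q$ such that, for large
$n$, the active set of the monochromatic line can always be taken to be a
union of at most $q$ intervals. Conlon and Kam\v{c}ev \cite{CK} studied
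$I(k,r)$ as a test of how far Shelah's strategy is necessary. By their work
and that of Leader and R\"aty \cite{LR} and Kam\v{c}ev and Spiegel \cite{KS},
$I(3,r)$ equals $r$ for odd $r$ and $r-1$ for even $r$. For $k\geq4$, Conlon
and Kam\v{c}ev asked whether $I(k,r)$ can exceed $r$ even by a constant factor.

Behind these questions lies a shortage of good colourings. Adding up the
letters of a word turns a line into an arithmetic progression, so the
constructions of Behrend \cite{Be} and Rankin \cite{Ra} give
\[
HJ(k,r)\geq 2^{c_{k}(\log r)^{\lceil\log k\rceil}}.
\]
In the same way one obtains line-free subsets of $[k]^{n}$ of density
$2^{-C_{k}(\log n)^{1/\lceil\log k\rceil}}$, and similar examples for the
multidimensional Szemer\'edi theorem. There has been work on the constants
and lower-order terms, for example by Polymath \cite{Po} and by
Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{HPSSS}. As far
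as we know, the exponent $\lceil\log k\rceil$ has not been improved for
any $k$.

Our main result replaces it by $k-1$, which is larger for every $k\geq4$.
Thus each extra letter gains a factor of $\log r$ in the exponent, where
Rankin's method needs the alphabet to double.

\medskip
\textbf{Theorem 1.} For each $k\geq3$ there are $c_{k},C_{k}>0$ such that
the following hold for all $r,n\geq2$.
\begin{itemize}
\item[(a)] $HJ(k,r)\geq2^{c_{k}(\log r)^{k-1}}$.
\item[(b)] Some subset of $[k]^{n}$ of density at least
$2^{-C_{k}(\log n)^{1/(k-1)}}$ contains no combinatorial line.
\item[(c)] Some subset of $[n]^{k-1}$ of density at least
$2^{-C_{k}(\log n)^{1/(k-1)}}$ contains no set
$\{x,x+de_{1},\dots,x+de_{k-1}\}$ with $d\neq0$.
\end{itemize}

The same colourings answer the question about intervals. The bound matches
the one that Theorem 1 gives for $HJ(k-1,r)$, apart from the constant in the
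exponent.

\medskip
\textbf{Theorem 2.} For each $k\geq4$ there is $c_{k}>0$ such that
$I(k,r)\geq2^{c_{k}(\log r)^{k-2}}$ for all sufficiently large $r$.
\medskip

The constants in Theorem 1 deteriorate quickly with $k$. With more work, the
exponent stays linear in $k$ over a wide range of parameters.

\medskip
\textbf{Theorem 3.} There is an absolute constant $\varepsilon>0$ such that
\[
HJ(k,r)\geq2^{(\log r)^{\varepsilon k}}
\]
whenever $k\geq3$ and $\log r\geq k^{3}$.
\medskip

These bounds are still very far from Shelah's upper bound. They also say
nothing new about van der Waerden numbers, because the construction uses
the affine independence of the $k$ points of a line.

\section{The proof of Theorem 1}

We colour a word according to how often each letter occurs, so that a line
becomes a `corner' in $\Z^{k}$. As in Behrend's construction, we pass from
integers to vectors of digits, and try to force the difference $v$ of a
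monochromatic corner to satisfy $\langle v,v\rangle=0$. As in Rankin's, we do
this recursively. The new step is to split $\langle v,v\rangle$ into $k$
terms, each of which is the difference of a corner made from $k-1$ of the
$k$ points. In this way a round of the recursion costs only one letter.

Let $I$ be a finite set with $|I|\geq2$. The \textit{corner} in $\Z^{I}$
with \textit{base} $x\in\Z^{I}$ and \textit{difference} $d\in\Z$ is the
family of points
\[
P^{a}=x+de_{a}\qquad(a\in I).
\]
We allow $d=0$. The base is not counted as a point of the corner. Note that
all the $P^{a}$ have the same coordinate sum.

For a positive integer $L$, let $F(k,L)$ be the logarithm of the least number
of colours in a colouring of $\Z^{k}$ for which every monochromatic corner has
difference divisible by $2^{L}$. Colouring by the first coordinate modulo
$2^{L}$ shows that $F(k,L)\leq L$. We shall prove that, for all $k\geq2$,
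\begin{equation}
F(k,L)=O_{k}\bigl(L^{1/(k-1)}\bigr).\label{main}
\end{equation}

Let $m\geq1$ and $B\geq2$ be integers. An \textit{$(m,B)$-linearisation} of
$\Z^{I}$ is a finite colouring of $\Z^{I}$ together with, for each colour, a
map $w:\Z\to\{-B,\dots,B\}^{m}$, subject to the following condition. If a
corner with base $x$ and difference $d$ is monochromatic, and $w$ is the map
belonging to its colour, then the vector
\[
v=w(x_{a}+d)-w(x_{a})
\]
is the same for all $a\in I$, and $v=0$ only if $B^{m}$ divides $d$.

The simplest linearisation records the carries in an addition. This device
is taken from the communication protocols in \cite{LPS,HPSSS}.

\medskip
\textbf{Lemma 4.} There is an $(m,B)$-linearisation of $\Z^{I}$ with at most
$|I|^{m}$ colours.
\medskip

\textit{Proof.} For every colour, let $w(n)=(w_{1}(n),\dots,w_{m}(n))$ list
the base $B$ digits of the residue of $n$ modulo $B^{m}$, least significant
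first. If $P\in\Z^{I}$ has coordinate sum $s$, then adding its coordinates
digit by digit gives
\[
\sum_{b\in I}w_{i}(P_{b})+\gamma_{i-1}=w_{i}(s)+B\gamma_{i}
\qquad(1\leq i\leq m),
\]
where $\gamma_{0}=0$ and $0\leq\gamma_{i}<|I|$. Colour $P$ by
$(\gamma_{1},\dots,\gamma_{m})$.

The colour and the coordinate sum determine $\sum_{b}w(P_{b})$, so this
vector is constant on a monochromatic corner. At $P^{a}$ it equals
$\sum_{b}w(x_{b})+w(x_{a}+d)-w(x_{a})$. Hence $v$ does not depend on $a$.
If $v=0$ then $x_{a}+d\equiv x_{a}\pmod{B^{m}}$.\hfill$\square$
\medskip

We now come to the key step.

\medskip
\textbf{Lemma 5.} Fix an $(m,B)$-linearisation of $\Z^{I}$. There are maps
$\pi_{J}:\Z^{I}\to\Z^{I\setminus J}$, one for each nonempty $J\subset I$
with $|I\setminus J|\geq2$, such that the following hold for every
monochromatic corner $(P^{a})_{a\in I}$ with difference $d$.
\begin{itemize}
\item[(i)] The points $\pi_{J}(P^{a})$, for $a\in I\setminus J$, form a
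corner in $\Z^{I\setminus J}$. Its difference $d_{J}$ satisfies
$|d_{J}|\leq4|I|mB^{2}$.
\item[(ii)] If $I$ can be partitioned into sets $J$ with $d_{J}=0$, then
$B^{m}$ divides $d$.
\end{itemize}

\textit{Proof.} Fix $a_{0}\in I$. Given $P\in\Z^{I}$, let $w$ be the map
belonging to its colour, and put $t(P)=\sum_{b\in I}w(P_{b})$. Define
\[
y_{a_{0}}(P)=w(P_{a_{0}})-t(P),\qquad y_{b}(P)=w(P_{b})\quad(b\neq a_{0}),
\]
and
\[
\pi_{J}(P)=\Bigl(\bigl\langle y_{b}(P),\sum_{c\in J}y_{c}(P)\bigr\rangle
\Bigr)_{b\in I\setminus J}.
\]

Consider a monochromatic corner with base $x$, and let $w$ and $v$ be as in
the definition of a linearisation. The vector $t(P^{a})$ equals
$t=v+\sum_{b}w(x_{b})$ for every $a$. Put $z_{a_{0}}=w(x_{a_{0}})-t$, and
$z_{b}=w(x_{b})$ for $b\neq a_{0}$. Then
\[
y_{a}(P^{a})=z_{a}+v,\qquad y_{b}(P^{a})=z_{b}\quad(b\neq a),\qquad
\sum_{b\in I}z_{b}=-v.
\]
Write $z_{J}=\sum_{c\in J}z_{c}$. If $a\notin J$ then
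$\sum_{c\in J}y_{c}(P^{a})=z_{J}$, and so
\[
\pi_{J}(P^{a})=\bigl(\langle z_{b},z_{J}\rangle\bigr)_{b\in I\setminus J}
+\langle v,z_{J}\rangle e_{a}.
\]
This is a corner with difference $d_{J}=\langle v,z_{J}\rangle$. The entries
of $v$, $t$ and $z_{J}$ have absolute value at most $2B$, $|I|B$ and $2|I|B$
respectively, which proves (i).

If $J$ runs over the parts of a partition of $I$, then
\[
\sum_{J}d_{J}=\bigl\langle v,\sum_{b\in I}z_{b}\bigr\rangle
=-\langle v,v\rangle.
\]
So if all these $d_{J}$ vanish then $v=0$, and (ii) follows.\hfill$\square$
\medskip

We prove (\ref{main}) by induction on $k$. For $k=2$ it follows from
$F(2,L)\leq L$. For $k\geq3$, set
\[
m=\lceil L^{1/(k-1)}\rceil,\qquad B=2^{\lceil L/m\rceil},\qquad
L'=\lceil\log(5kmB^{2})\rceil,
\]
so that $L'=O_{k}(L^{(k-2)/(k-1)})$. Let $\kappa$ be the colouring of
$\Z^{k}$ from Lemma 4, and let $\chi$ be a colouring of $\Z^{k-1}$ that
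attains $F(k-1,L')$. Give $P\in\Z^{k}$ the colour
\[
\bigl(\kappa(P),\chi(\pi_{\{1\}}(P)),\dots,\chi(\pi_{\{k\}}(P))\bigr).
\]

Suppose that a corner with difference $d$ is monochromatic. For each
$c\in[k]$, Lemma 5(i) gives a corner in $\Z^{k-1}$ which is monochromatic for
$\chi$. Its difference $d_{\{c\}}$ is therefore divisible by $2^{L'}$. As
$|d_{\{c\}}|\leq4kmB^{2}<2^{L'}$, we have $d_{\{c\}}=0$. By Lemma 5(ii),
$d$ is divisible by $B^{m}$, and hence by $2^{L}$. Thus
\[
F(k,L)\leq m\log k+kF(k-1,L')
=O_{k}\bigl(m+(L')^{1/(k-2)}\bigr)=O_{k}\bigl(L^{1/(k-1)}\bigr),
\]
which is (\ref{main}).

To deduce the theorem, take a colouring of $\Z^{k}$ that attains $F(k,L)$.
Give a word in $[k]^{n}$ the colour of $(n_{1},\dots,n_{k})$, where $n_{a}$ is
the number of times that $a$ occurs in it. A line with active set $S$ becomes
a corner with difference $|S|$, so no line is monochromatic if $n<2^{L}$.
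Therefore
\begin{equation}
F(k,L)\leq\log r\quad\mbox{implies}\quad HJ(k,r)\geq2^{L}.\label{toHJ}
\end{equation}
By (\ref{main}) this gives (a) for large $r$, and the remaining values of $r$
are covered by decreasing $c_{k}$, since $HJ(k,r)\geq2$. For (b), take
$L=\lceil\log(n+1)\rceil$ and choose a largest colour class. For (c), use the
same $L$ and give $x\in[n]^{k-1}$ the colour of
$(x_{1},\dots,x_{k-1},-\sum_{i}x_{i})$. The set
$\{x,x+de_{1},\dots,x+de_{k-1}\}$ becomes a corner with difference $d$, where
$0<|d|<n$, so again a largest colour class will do.\hfill$\square$
\medskip

The bound (\ref{main}) also applies to the Exactly-$N$ problem of Chandra,
Furst and Lipton \cite{CFL}. Here each of $k$ players has a number from $[N]$
that is visible only to the others, and they must decide whether the sum is
$N$. Each player forms a point of $\Z^{k}$ by filling in the value that would
make the sum equal to $N$. These points are a corner whose difference $d$
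satisfies $|d|<kN$, and $d=0$ exactly when the sum is $N$. So it is enough for
one player to announce a colour and for the others to say whether they agree.
This takes $O_{k}((\log N)^{1/(k-1)})$ bits, compared with
$O_{k}((\log N)^{1/\lceil\log k\rceil})$ in \cite{HPSSS}.

\section{The proof of Theorem 2}

Here too we omit one letter at a time, now counting adjacent pairs of letters
in place of single letters. For a word $u\in[k]^{n}$, let $1u$ be $u$ with an
extra letter $1$ placed in front. For $c\in[k]$, let
$N_{c}(u)\in\Z^{[k]\setminus\{c\}}$ be the vector whose entry at $b$ is the
number of places in $1u$ where $c$ is immediately followed by $b$. Let $\chi$
be a colouring of $\Z^{k-1}$ that attains $F(k-1,L)$, and give $u$ the colour
\[
\bigl(\chi(N_{1}(u)),\dots,\chi(N_{k}(u))\bigr).
\]

Consider a line, and let $u^{a}$ be its word with the letter $a$ on the active
set. Suppose that the active set has $q$ maximal intervals, of which $q_{c}$
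come immediately after a fixed letter $c$ (possibly the extra letter). Then
$q=q_{1}+\dots+q_{k}$.

Let $a\neq c$. Every $c$ in $1u^{a}$ is a fixed letter. The letter following
it, if there is one, is either fixed as well or is the first letter of an
active interval. Hence $N_{c}(u^{a})=x+q_{c}e_{a}$, where $x$ does not depend
on $a$. In other words, the points $N_{c}(u^{a})$ with $a\neq c$ form a corner
with difference $q_{c}$.

If the line is monochromatic then $2^{L}$ divides every $q_{c}$, and so
$q\geq2^{L}$. This holds for every $n$. Thus $I(k,r)\geq2^{L}$ whenever
$kF(k-1,L)\leq\log r$, and the theorem follows from
(\ref{main}).\hfill$\square$

\section{The proof of Theorem 3}

When $k$ is large, the construction of Section 2 is wasteful in two ways. The
recursion has about $k!$ branches, and Lemma 4 pays separately for each digit.
We deal with the first problem by removing letters in blocks, and merging all
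branches that have removed the same blocks. We deal with the second by finding
a linearisation which has exponentially many digits but only $2^{O(k^{2})}$
colours.

\medskip
\textbf{Lemma 6.} Let $k\geq8$, let $p$ be even with $2\leq p\leq k$, and let
$m\geq4p$. Suppose that, whenever $k/4\leq h\leq k$ and $B\geq2$, there is an
$(m,B)$-linearisation of $\Z^{h}$ with at most $2^{t}$ colours. Then, for
$L=\lfloor(m/2p)^{p/2}\rfloor$,
\[
F(k,L)\leq2^{p}\bigl(t+3p\log(20km)\bigr).
\]

\textit{Proof.} Starting from $L_{0}=L$, define
\[
B_{i}=2^{\lceil L_{i}/m\rceil},\qquad M_{i}=5kmB_{i}^{2},\qquad
L_{i+1}=p\log M_{i}.
\]
Then $L_{i+1}\leq(2p/m)L_{i}+p\log(20km)$. Since $2p/m\leq1/2$, this gives
\begin{equation}
L_{p/2}\leq1+2p\log(20km)\leq3p\log(20km).\label{last}
\end{equation}

Split $[k]$ into blocks $J_{1},\dots,J_{p}$, each of size at least
$\lfloor k/p\rfloor$. For $T\subset[p]$ with $|T|\leq p/2$, let $I_{T}$ be the
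union of the blocks $J_{j}$ with $j\notin T$. Note that $|I_{T}|\geq k/4\geq2$.
If $|T|=i<p/2$, fix an $(m,B_{i})$-linearisation of $\Z^{I_{T}}$ whose
colouring $\kappa_{T}$ has at most $2^{t}$ colours. For $j\notin T$, let
$\pi_{T,j}:\Z^{I_{T}}\to\Z^{I_{T\cup\{j\}}}$ be the map that Lemma 5 gives for
the block $J_{j}$.

Define maps $f_{T}:\Z^{k}\to\Z^{I_{T}}$ by letting $f_{\emptyset}$ be the
identity and, when $|T|=i+1$, setting
\[
f_{T}=\sum_{j\in T}M_{i}^{j-1}\,
\pi_{T\setminus\{j\},j}\circ f_{T\setminus\{j\}}.
\]
The colour of $P\in\Z^{k}$ records $\kappa_{T}(f_{T}(P))$ for each $T$ with
$|T|<p/2$. For each $T$ with $|T|=p/2$, it also records the first coordinate
of $f_{T}(P)$ modulo the integer $2^{L_{p/2}}=M_{p/2-1}^{p}$. By (\ref{last}),
the number of colours is within the stated bound.

Let $(P^{a})$ be a monochromatic corner with difference $d$. We claim that,
for each $T$, the points $f_{T}(P^{a})$ with $a\in I_{T}$ form a corner, with
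difference $d_{T}$ say. This is clear for $T=\emptyset$. Suppose it holds for
all $T$ of size $i<p/2$. The corner for such a $T$ is monochromatic for
$\kappa_{T}$. So by Lemma 5(i), the map $\pi_{T,j}$ sends its points indexed
by $I_{T\cup\{j\}}$ to a corner, whose difference $d_{T,j}$ satisfies
$|d_{T,j}|<M_{i}$. An integer combination of corners is a corner. The claim
therefore holds when $|T|=i+1$, with
\[
d_{T}=\sum_{j\in T}M_{i}^{j-1}d_{T\setminus\{j\},j}.
\]
This formula shows that $|d_{T}|<M_{i}^{p}=2^{L_{i+1}}$. It also shows that
$d_{T}=0$ only if every $d_{T\setminus\{j\},j}$ is zero, as one sees by taking
the least $j$ with a nonzero term and reducing modulo $M_{i}^{j}$.

We now work backwards. If $|T|=p/2$ then the colouring forces $2^{L_{p/2}}$ to
divide $d_{T}$, so $d_{T}=0$. Let $|T|=i<p/2$, and suppose that
$d_{T\cup\{j\}}=0$ for all $j\notin T$. Then $d_{T,j}=0$ for all $j\notin T$,
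so $B_{i}^{m}$ divides $d_{T}$ by Lemma 5(ii). If $i\geq1$ then
$|d_{T}|<2^{L_{i}}\leq B_{i}^{m}$, and so $d_{T}=0$. On reaching $i=0$ we find
that $d$ is divisible by $B_{0}^{m}$, and hence by $2^{L}$.\hfill$\square$
\medskip

The next proof uses a vanishing product to write a function of $h$ variables
as a sum of functions that each omit a variable. This idea goes back to
Grolmusz \cite{Gr}, and was developed for functions on finite alphabets in
\cite{ACFN,CS}. We need an approximate version on the circle
$\T=\mathbb{R}/\Z$. Write $e(\theta)=e^{2\pi i\theta}$ and
$\varepsilon_{0}=10^{-5}$.

\medskip
\textbf{Lemma 7.} If $h$ is sufficiently large, $m\leq2^{\varepsilon_{0}h}$
and $B\geq2$, then there is an $(m,B)$-linearisation of $\Z^{h}$ with
$2^{O(h^{2})}$ colours. The implied constant is absolute.
\medskip

\textit{Proof.} Fix $u\in\{0,\frac{1}{100},\dots,\frac{99}{100}\}^{h}$. For
$\theta\in\T^{h}$, call an index $a$ \textit{near} if $\theta_{a}-u_{a}$ lies
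in $[-\frac{1}{200},\frac{1}{200})$ modulo 1. Call $\theta$ \textit{typical}
if the number of near indices is between $h/200$ and $3h/200$. We first find
functions $G_{1},\dots,G_{h}$ on $\T^{h}$, depending on $u$, such that $G_{a}$
does not depend on $\theta_{a}$, $|G_{a}|\leq3^{h}$, and
\begin{equation}
\Bigl|e(\theta_{1}+\dots+\theta_{h})-\sum_{a}G_{a}(\theta)\Bigr|
\leq2^{-h/200}\qquad\mbox{for all typical }\theta.\label{approx}
\end{equation}

Write $\theta_{a}=\phi_{a}+\eta_{a}$, where $\phi_{a}=u_{a}$ and
$\eta_{a}\in[-\frac{1}{200},\frac{1}{200})$ if $a$ is near, and
$\phi_{a}=\theta_{a}$ and $\eta_{a}=0$ otherwise. Put $\eta=\sum_{a}\eta_{a}$
and $D=\lceil h/200\rceil$. If $\theta$ is typical then $|\eta|\leq3D/200$. So
$e(\eta)$ differs from its Taylor polynomial of degree $D-1$ by at most
\[
(2\pi|\eta|)^{D}/D!\leq(6\pi e/200)^{D}\leq2^{-D}.
\]
Substitute this polynomial for $e(\eta)$ in
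$e(\sum_{a}\theta_{a})=e(\eta)\prod_{a}e(\phi_{a})$, and expand it into
monomials in the $\eta_{a}$. The set $V$ of indices occurring in any one
monomial has size at most $D-1<h/200$. A typical $\theta$ therefore has a near
index outside $V$, which gives
\[
\prod_{a\notin V}\bigl(e(\phi_{a})-e(u_{a})\bigr)=0.
\]
On multiplying out, this identity expresses $\prod_{a\notin V}e(\phi_{a})$ as
a sum of fewer than $2^{h}$ terms of modulus 1, each of which omits $\phi_{a}$
for some $a\notin V$. After making this replacement for every monomial, we
have a sum in which each term is independent of some $\theta_{a}$. Assign each
term to one such $a$, and let $G_{a}$ be the sum of the terms assigned to $a$.
Then (\ref{approx}) holds, and for every $\theta$ we have
$|G_{a}(\theta)|\leq2^{h}\exp(2\pi\sum_{b}|\eta_{b}|)\leq3^{h}$.

We now define the colouring. Let $P\in\Z^{h}$ have coordinate sum $s$, and
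regard $P/B^{j}$ as a point of $\T^{h}$ for $1\leq j\leq m$. The colour of $P$
consists of the following three items.
\begin{itemize}
\item A vector $u$ for which each $P/B^{j}$ has between $3h/400$ and $5h/400$
near indices. For a random $u$ this number of indices is binomial with
parameters $h$ and $1/100$. So by Hoeffding's inequality a random $u$ fails
with probability at most $2me^{-h/80000}<1$.
\item The integers $\lfloor2^{h}A_{a}(P)\rfloor$ for $a\in[h]$, where, using
the functions $G_{a}$ for this $u$,
\[
A_{a}(P)=\mathrm{Re}\sum_{j=1}^{m}e(-s/B^{j})\,G_{a}(P/B^{j}).
\]
\item The midpoint $\omega\in(0,1)$ of one of the $2hm$ arcs
$[\frac{l}{2hm},\frac{l+1}{2hm})$ that contains none of the $hm$ points
$P_{a}/B^{j}$ of $\T$.
\end{itemize}
Since $|A_{a}(P)|\leq m3^{h}\leq4^{h}$, there are $2^{O(h^{2})}$ colours.

For the map $w$, put $\lambda_{0}(n)=0$, and for $1\leq j\leq m$ let
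$\lambda_{j}(n)$ be the representative of $n/B^{j}$ modulo 1 in
$(\omega-1,\omega]$. Define $w_{j}(n)=B\lambda_{j}(n)-\lambda_{j-1}(n)$. This
is an integer, and its absolute value is less than $B+1$.

Consider a monochromatic corner $(P^{a})$ with base $x$ and difference $d$.
Its points have the same $u$, $\omega$ and $s$, and $\sum_{a}x_{a}=s-d$. Let
$\delta_{j}$ be the representative of $d/B^{j}$ modulo 1 in
$(-\frac{1}{2},\frac{1}{2}]$. Since $x$ differs from $P^{1}$ in at most one
coordinate, each $x/B^{j}$ is typical. Also
$G_{a}(P^{a}/B^{j})=G_{a}(x/B^{j})$. So applying (\ref{approx}) to $x/B^{j}$
and to $P^{1}/B^{j}$ gives
\[
\Bigl|\sum_{a}A_{a}(P^{a})-\sum_{j=1}^{m}\cos2\pi\delta_{j}\Bigr|
\leq m2^{-h/200},\qquad
\Bigl|\sum_{a}A_{a}(P^{1})-m\Bigr|\leq m2^{-h/200}.
\]
As the corner is monochromatic, $|A_{a}(P^{a})-A_{a}(P^{1})|\leq2^{-h}$ for
each $a$. Hence
\[
8\sum_{j=1}^{m}\delta_{j}^{2}\leq\sum_{j=1}^{m}(1-\cos2\pi\delta_{j})
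\leq2m2^{-h/200}+h2^{-h}.
\]
For large $h$ it follows that $|\delta_{j}|<1/(4hm)$ for all $j$.

The point $(x_{a}+d)/B^{j}$ is a coordinate of $P^{a}/B^{j}$, so its distance
from $\omega$ in $\T$ is at least $1/(4hm)$. Therefore
$\lambda_{j}(x_{a}+d)-\lambda_{j}(x_{a})=\delta_{j}$. With $\delta_{0}=0$, we
obtain
\[
w_{j}(x_{a}+d)-w_{j}(x_{a})=B\delta_{j}-\delta_{j-1},
\]
which does not depend on $a$. If this vanishes for every $j$ then
$\delta_{1}=\dots=\delta_{m}=0$, and so $B^{m}$ divides $d$.\hfill$\square$
\medskip

It remains to choose the parameters. Colouring a word by its number of $1$s
shows that $HJ(k,r)\geq r$. So, by taking $\varepsilon$ small, we may assume
that $k$ is larger than any given constant. Put $\ell=\log r\geq k^{3}$.

Suppose first that $\ell\leq2^{4k}$. Let $p$ be the largest even integer not
exceeding $\frac{1}{4}\log\ell$, so that $\frac{1}{8}\log\ell\leq p\leq k$,
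and let $m=\lfloor2^{\varepsilon_{0}k/4}\rfloor$. By Lemma 7 we may apply
Lemma 6 with $t=O(k^{2})$. This gives $F(k,L)=O(k^{2}\ell^{1/4})$, which is at
most $\ell$. Since $m/2p\geq2^{\varepsilon_{0}k/5}$, we have
$L\geq\lfloor\ell^{\varepsilon_{0}k/80}\rfloor$.

Now suppose that $\ell>2^{4k}$. Let $p$ be the largest even integer not
exceeding $k$, and let $m=\lceil\ell^{1/2}\rceil$. By Lemma 4 we may apply
Lemma 6 with $t=m\log k$. This gives $F(k,L)=O(\ell^{3/4}\log\ell)$, which is
again at most $\ell$. Since $m/2p\geq\ell^{1/4}$, we have
$L\geq\lfloor\ell^{(k-1)/8}\rfloor$.

In both cases $F(k,L)\leq\log r$ for some $L\geq(\log r)^{\varepsilon k}$, and
Theorem 3 follows from (\ref{toHJ}).\hfill$\square$

\begin{thebibliography}{99}
\bibitem{ACFN} A. Ada, A. Chattopadhyay, O. Fawzi and P. Nguyen, The NOF
multiparty communication complexity of composed functions,
\textit{Comput. Complexity} 24 (2015), 645--694.

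\bibitem{Be} F. A. Behrend, On sets of integers which contain no three terms
in arithmetical progression, \textit{Proc. Nat. Acad. Sci. USA} 32 (1946),
331--332.

\bibitem{CFL} A. K. Chandra, M. L. Furst and R. J. Lipton, Multi-party
protocols, \textit{Proc. 15th ACM Symposium on Theory of Computing} (1983),
94--99.

\bibitem{CS} A. Chattopadhyay and M. Saks, The power of super-logarithmic
number of players, \textit{Proc. APPROX/RANDOM} (2014).

\bibitem{CK} D. Conlon and N. Kam\v{c}ev, Intervals in the Hales-Jewett
theorem, arXiv:1801.08919.

\bibitem{Gr} V. Grolmusz, The BNS lower bound for multi-party protocols is
nearly optimal, \textit{Inform. and Comput.} 112 (1994), 51--54.

\bibitem{HJ} A. W. Hales and R. I. Jewett, Regularity and positional games,
\textit{Trans. Amer. Math. Soc.} 106 (1963), 222--229.

\bibitem{HPSSS} L. Hambardzumyan, T. Pitassi, S. Sherif, M. Shirley and
A. Shraibman, An improved protocol for ExactlyN with more than 3 players,
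\textit{Proc. Innovations in Theoretical Computer Science} (2024).

\bibitem{KS} N. Kam\v{c}ev and C. Spiegel, Another note on intervals in the
Hales-Jewett theorem, arXiv:1811.04628.

\bibitem{LR} I. Leader and E. R\"aty, A note on intervals in the Hales-Jewett
theorem, arXiv:1802.03087.

\bibitem{LPS} N. Linial, T. Pitassi and A. Shraibman, On the communication
complexity of high-dimensional permutations, \textit{Proc. Innovations in
Theoretical Computer Science} (2019).

\bibitem{Po} D. H. J. Polymath, Density Hales-Jewett and Moser numbers,
arXiv:1002.0374.

\bibitem{Ra} R. A. Rankin, Sets of integers containing not more than a given
number of terms in arithmetical progression, \textit{Proc. Roy. Soc.
Edinburgh Sect. A} 65 (1960/61), 332--344.

\bibitem{Sh} S. Shelah, Primitive recursive bounds for van der Waerden
numbers, \textit{J. Amer. Math. Soc.} 1 (1988), 683--697.
\end{thebibliography}

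\end{document}
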